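# Weakly reversible reaction networks are stochastically permanent, uniformly in the volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weakly reversible mass-action systems were recently shown to be positive recurrent at each fixed volume and permanent in the deterministic limit. We prove one Lyapunov inequality that contains both results, with constants independent of the volume and of the communicating class. It shows that every stationary law is dominated by a Poisson law up to a factor of optimal order. It also shows that, after a polynomial time, the concentrations lie in a fixed compact subset of the open orthant, except with probability exponentially small in the volume. We deduce large-volume limit theorems for the stationary laws of all weakly reversible networks. The same construction proves the extended permanence conjecture for endotactic systems.

## 1. Introduction

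### The model

Write $\mathbb N=\{0,1,\dots\}$, $|\cdot|$ for the $\ell^1$ norm and $\|\cdot\|$ for the maximum norm. Put $c^y=\prod c_i^{y_i}$ and $x!=\prod x_i!$. Logarithms and inequalities of vectors are coordinatewise.

A *network* is a finite nonempty set $\mathcal R$ of reactions $r:y\to y'$ between distinct *complexes* $y,y'\in\mathbb N^d$. It is *weakly reversible* if every reaction lies on a directed cycle. Let $M$ be the largest size $|y|$ of a complex, and let $\mathcal S$ be the span of the vectors $y'-y$. The deterministic model is

$$\dot c=\sum_{r:y\to y'}\kappa_r\,c^y\,(y'-y).\tag{1}$$

Its *positive classes* are the sets $(c_0+\mathcal S)\cap(0,\infty)^d$.

The stochastic model $X$ at volume $V\ge1$ jumps from $x\ge y$ to $x-y+y'$ at rate

$$\kappa_r\,V^{1-|y|}\,\frac{x!}{(x-y)!}.\tag{2}$$

We write $\mathcal L$ for its generator. Under weak reversibility every communicating class $\Gamma$ is closed.

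Throughout, $\kappa_r\in[\kappa_-,\kappa_+]\subset(0,\infty)$. The coefficients may be arbitrary predictable processes. The *Markov case* is the case in which they depend only on the current state; it includes constant coefficients.

### What was known

Cappelletti and Cuniberti [7] proved positive recurrence for all weakly reversible networks. Another proof is due to Peng, Deng, Zou and Li [15], and the two-species case is in [1]. The best general estimate of the stationary law is that of [15]. At fixed volume and on a fixed class, for every $\delta>0$,

$$x!\,\pi(x)\le C_{\delta,\Gamma}\exp\big(\delta\|x\|\log(2+\|x\|)\big).\tag{3}$$

For (1) with constant coefficients, persistence and permanence of weakly reversible systems were proved by OpenAI [13, 14].

These results do not connect the two models. Kurtz's theorem [10] connects them on bounded time intervals, but for general networks their long-time behaviours can differ completely [4]. To study stationary laws as $V\to\infty$ one needs estimates uniform in $V$. For complex-balanced systems these follow from the Poisson product formula [6]. Anderson, Craciun, Gopalkrishnan and Wiuf [5] used that formula to show that $-V^{-1}\log\pi_V$ converges to a Lyapunov function of (1). They proved the same for birth–death models and raised the question for more general networks. Finite-time large-volume estimates are known for a class of strongly endotactic networks [2].

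### Results

In Theorems 1–4 the network is weakly reversible. In Theorems 1–3 the constants depend only on the network, on $\kappa_\pm$ and, where it appears, on the compact set $\Omega$.

**Theorem 1 (uniform Lyapunov inequality).** *Let $\Omega\subset(0,\infty)^d$ be compact. There are constants $N,C\ge1$ and a convex function $U:(0,\infty)^d\to[0,\infty)$ such that*

$$\|\nabla U(c)-\log c\|\le C\ \text{ a.e.},\qquad \{U=0\}\text{ is compact and contains }\Omega+[0,N]^d,\tag{4}$$

*and the following holds. For $V\ge1$ put $E(x)=\exp\big(V\,U((x+N\mathbf 1)/V)\big)$. There is a function $\mathcal W$ on $\mathbb N^d$, with $0\le\mathcal W(x)\le C(V+|x|)^CE(x)$, such that*

$$\mathcal L\mathcal W(x)\le V\Big(-\frac{E(x)}{C}+C\min_\Gamma E\Big)\tag{5}$$

*for every class $\Gamma$, every $x\in\Gamma$ and all values of the coefficients.*

*The process does not explode. In the Markov case each class is positive recurrent, and its stationary law satisfies*

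$$\sum_{x\in\Gamma}\pi_{V,\Gamma}(x)\,E(x)\le C^2\min_\Gamma E .\tag{6}$$

Let $\mu_V(x)=V^{|x|}/x!$ be the Poisson weight.

**Theorem 2 (Poisson domination).** *In the Markov case, for all $V\ge1$, all classes $\Gamma$ and all $x\in\Gamma$,*

$$\pi_{V,\Gamma}(x)\le e^{C(V+|x|)}\,\frac{\mu_V(x)}{\mu_V(\Gamma)} .$$

At $V=1$ this replaces the error $e^{o(|x|\log|x|)}$ in (3) by $e^{O(|x|)}$. The order $V+|x|$ is optimal: for $0\rightleftharpoons A$ with equilibrium $a$, the ratio of the two laws is $e^{(1-a)V}a^x$.

**Theorem 3 (stochastic permanence).** *For every compact $\Omega\subset(0,\infty)^d$ there are a compact $\Omega'\subset(0,\infty)^d$ and $\beta,C>0$ with the following property. If $V\ge1$, the class $\Gamma$ meets $V\Omega$, and $x\in\Gamma$, then*

$$\mathbb P_x\big(X_t/V\notin\Omega'\big)\le Ce^{-\beta V}\qquad\text{for all }t\ge C(V+|x|)^C .$$

*If $x\in V\Omega$, the bound holds for all $t\ge0$. In the Markov case it also holds under $\pi_{V,\Gamma}$.*

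The starting state may be arbitrarily large or lie on the boundary of the orthant.

**Theorem 4 (large-volume limit).** *Let the coefficients be constant and let $x_V/V\to c_0\in(0,\infty)^d$. Let $P$ be the positive class of $c_0$, and $\pi_V$ the stationary law on the class $\Gamma_V$ of $x_V$.*

*(a) The laws of $X/V$ under $\pi_V$ have bounded exponential moments. Every limit point is an invariant measure of (1) with compact support in $P$.*

*(b) Every sequence $V\to\infty$ has a subsequence along which*

$$-V^{-1}\log\pi_V(z_V)\to\Phi(c)\qquad\text{whenever }z_V\in\Gamma_V,\ z_V/V\to c\in P .$$

*The limit $\Phi$ is locally Lipschitz and nonincreasing along solutions of (1). It satisfies $\min\Phi=0$ and $\Phi\ge U$, where $U$ is given by Theorem 1 for a neighbourhood $\Omega$ of $c_0$.*

*(c) Suppose $c_*$ is globally asymptotically stable in $P$, and let $c(t)$ solve (1) from $c_0$. For every $\epsilon>0$ there is $\beta>0$ such that, for large $V$,*

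$$\sup_{t\ge0}\ \mathbb P_{x_V}\big(|X_t/V-c(t)|>\epsilon\big)\le e^{-\beta V}.$$

*Hence the limits $t\to\infty$ and $V\to\infty$ commute, all stationary moments converge, and every $\Phi$ in (b) vanishes only at $c_*$.*

*(d) Suppose also that the Jacobian $J$ of (1) at $c_*$ is Hurwitz on $\mathcal S$, and that $x_V/V-c_0=o(V^{-1/2})$. Then under $\pi_V$, $\sqrt V(X/V-c_*)$ converges to the stationary Gaussian law of the linear noise approximation.*

A network is *endotactic* if, for every $p\in\mathbb R^d$ and every reaction with $p\cdot(y'-y)>0$, some reaction $\bar y\to\bar y'$ has $p\cdot(\bar y'-\bar y)<0$ and $p\cdot\bar y>p\cdot y$. Weakly reversible networks are endotactic.

**Theorem 5 (extended permanence).** *Let the network be endotactic and the $\kappa_r(t)$ measurable. Every positive class contains a compact set that each solution of (1) in the class enters in finite time and never leaves.*

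Craciun, Nazarov and Pantea [8] conjectured this and proved it for $d=2$. The strongly endotactic case is in [11], and the weakly reversible case with constant coefficients is in [14]. Theorems 1–3 cannot be extended to endotactic networks, since these can be transient [4].

We do not prove a general lower bound matching Theorem 2, or uniqueness of the limit in Theorem 4(b). The constants are not explicit.

### Method

Several ideas come from [7, 15]: measuring a reaction by the molecules it leaves unused, combining translation with Dickson's lemma, and summing corrected exponentials over directions. The geometric discounting of preparatory steps is from [7]. The coordinate-by-coordinate choice of slopes in Section 3 develops a construction of [13, 7].

Those works use finitely many directions, with constants that depend on the direction, and approximate $\log c$ up to a small multiple of its size. We need a bounded error at all scales, and so infinitely many directions. Section 2 constructs a boundary correction that is uniform over all directions, using the record levels of a path. Section 3 constructs slopes that approximate $\log c$ with bounded error. Section 4 combines them, and Section 5 derives Theorems 2–5.

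We use Dickson's lemma in two forms. Every subset of $\mathbb N^n$ has finitely many minimal elements. Every infinite sequence in $\mathbb N^n$ has a nondecreasing subsequence.

## 2. Correcting one exponential

In this section the network is weakly reversible. A *step* at $x$ is a reaction $y\to y'$ with $y\le x$. It leads to $x'=x-y+y'$, and its *stock* is $x-y$. A path of steps can be translated by any nonnegative vector. By weak reversibility, every step can be undone by a path of steps with the same stock.

Call $(p,q)\in\mathbb R^d\times\mathbb R^d$ *$(\gamma,\varrho)$-aligned on $Z\subset\mathbb Z^d$* if $\|q\|\le\varrho\gamma$ and, for each $\zeta\in Z$, the numbers $p\cdot\zeta$ and $q\cdot\zeta$ are both zero, both at least $\gamma$, or both at most $-\gamma$.

When $\log c$ is close to $p+q$, the function $e^{p\cdot x}$ is the natural candidate for negative drift. It can fail at the boundary, where some reactions cannot fire. The next proposition repairs it.

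**Proposition 6.** *There are a finite set $Z\subset\mathbb Z^d$, a constant $C_0$ and a function $L:[1,\infty)\to[1,\infty)$, depending only on the network, with the following property. Let $s,\varrho\ge1$ and $\gamma\ge L(\varrho)s$, and let $(p,q)$ be $(\gamma,\varrho)$-aligned on $Z$. Then there is $W:\mathbb N^d\to[0,\infty)$ such that:*

*(a) $W(x)\le C_0\,e^{p\cdot x+C_0\|p\|}$.*

*(b) $W(x')-W(x)\le C_0\,e^{p\cdot(x-y)}$ for every step.*

*(c) If $x$ does not minimize $z\mapsto p\cdot z$ on its class, then for all $a_r\in[e^{-s},e^s]$,*

$$\sum_{\text{steps at }x}a_r\,e^{(p+q)\cdot y}\big(W(x')-W(x)\big)\le-e^{p\cdot x-C_0(\|q\|+\gamma)}.$$

### 2.1 Two reductions

**Finite classes.** Add a species, replace each complex $y$ by $(y,M-|y|)$, and extend $p,q$ by zero. The new network is weakly reversible and has finite classes. We construct $W$ for this network.

This suffices. The functions $x\mapsto W(x,n-|x|)$ satisfy (a) uniformly in $n$, and any fixed path of the original network lifts to the new one for large $n$. A pointwise subsequential limit as $n\to\infty$ therefore satisfies (a)–(c).

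**Orders.** Let $[\,\cdot\,]:\mathbb Z^d\to\Lambda$ be a homomorphism onto a totally ordered abelian group. The order need not be archimedean. We will find a finite set $Z_*$, a constant $C_0$ and a function $L$ that work for all pairs that are aligned on $Z_*$ and have the same signs there as $[\,\cdot\,]$.

This also suffices, by a compactness argument familiar from universal Gröbner bases [16]. The sign functions of these homomorphisms are exactly the odd functions $\mathbb Z^d\to\{-,0,+\}$ whose nonnegative set is closed under addition. They form a compact set in the product topology. Agreement with $[\,\cdot\,]$ on its set $Z_*$ defines an open neighbourhood. Choose a finite subcover, let $Z$ be the union of the corresponding sets $Z_*$, and take the largest $C_0$ and $L$. The sign function of any $q\in\mathbb R^d$ lies in one of these neighbourhoods.

Now fix $[\,\cdot\,]$, and let it ignore the added coordinate. The *level* of a step is $[x-y]$. Let $Y\subset\Lambda$ be the image of the set of complexes.

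For finite $\Delta\subset\Lambda_{>0}$, let $\langle\Delta\rangle$ be the monoid it generates. Let $B,B'\subset\Lambda$ be finite. Dickson's lemma, applied to coefficient vectors, gives three facts.

- **(D1)** The positive elements of $B+\langle\Delta\rangle$ lie in $\langle\Delta'\rangle$ for some finite $\Delta'\subset\Lambda_{>0}$ containing $\Delta$.
- **(D2)** $B-\langle\Delta\rangle$ contains no infinite strictly increasing sequence.
- **(D3)** $(B+\langle\Delta\rangle)\cap(B'-\langle\Delta\rangle)$ is finite.

For (D1), take for each element of $B$ the minimal coefficient vectors giving a positive value. For (D2) and (D3), note that every sequence in $\langle\Delta\rangle$ has a nondecreasing subsequence.

### 2.2 Clusters

For $t\in\Lambda$, let $K_t(x)$ be the set of states reachable from $x$ by steps of level at most $t$. Define $K_t^-(x)$ in the same way with levels below $t$. We call these sets *clusters*. For each $t$, each kind partitions the state space. A whole communicating class is a cluster.

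Order states by $[x]$ and break ties lexicographically. This gives a translation-invariant total order $\prec$. Let $o(K)$ be the least state of a cluster $K$, and put $b(K)=[o(K)]$.

**Lemma 7.** *There are finite sets $\Delta_0\subset\Lambda_{>0}$ and $F_1\subset\Lambda$ such that:*

*(i) $[x]-b(K)\in\langle\Delta_0\rangle$ for every cluster $K$ and every $x\in K$.*

*(ii) If $K_t^-(x)$ does not contain $o(K_t(x))$, then $t-b(K_t^-(x))\in F_1$.*

*Proof.* Suppose $x$ is not least in its class. Let $\tau(x)$ be the least $t$ for which $K_t(x)$ contains a state $\prec x$, and put $a(x)=\tau(x)-[x]$. Then $x$ is least in $K^-_{\tau(x)}(x)$. Some state $z$ of this cluster has a step of level $[z-y]=\tau(x)$.

We claim that $a$ takes finitely many values. Otherwise Dickson's lemma gives triples $(x_1,z_1,y)$ and $(x_2,z_2,y)$ as above, with $x_1\le x_2$, $z_1\le z_2$ and $a(x_1)\ne a(x_2)$.

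Translating a descending path from $x_1$ by $x_2-x_1$ gives $a(x_2)\le a(x_1)$. Next take a path from $z_1$ to $x_1$ with levels below $\tau(x_1)$, and translate it by $z_2-z_1$. This shows that $x_1+z_2-z_1\in K^-_{\tau(x_2)}(x_2)$. Hence $[x_1]+\tau(x_2)-\tau(x_1)\ge[x_2]$, that is, $a(x_2)\ge a(x_1)$. This contradiction proves the claim.

Let $F_1$ be the range of $a$. In (ii) we have $\tau(o(K_t^-(x)))=t$, so (ii) follows.

For each $f\in F_1$, consider the finitely many coordinatewise minimal states $m$ with $a(m)=f$. Put $v_m=m-o(K_{\tau(m)}(m))\succ0$. If $a(x)=f$ and $x\ge m$, translation gives $x-v_m\in K_{\tau(x)}(x)$. Every cluster that contains $x$ as a non-least state contains $K_{\tau(x)}(x)$. So repeated subtraction of vectors $v_m$ leads from any $x\in K$ to $o(K)$. This proves (i), with $\Delta_0$ the set of nonzero $[v_m]$. ∎

### 2.3 Record words

A *word* is a finite nonincreasing sequence in $\Lambda$. Write $P<Q$ if $P$ has the smaller multiplicity at the largest letter where the multiplicities differ. Words over a finite alphabet are well ordered. The truncations $P_{\ge t}$ and $P_{>t}$, which keep the indicated letters, are nondecreasing in $P$.

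A step of a path is a *record* if its level is at least that of every earlier step. The *word of the path* consists of the levels of its records. Prepending a step of level $u$ changes the word from $P$ to $P_{\ge u}u$.

A *root* is a state that minimizes $[\,\cdot\,]$ in its class. Let $\omega(x)$ be the least word of a path from $x$ to a root, and call such a path *optimal*. These words have three properties.

- **(W1)** $\omega_{>t}$ is constant on $K_t(x)$, and $\omega_{\ge t}$ is constant on $K_t^-(x)$.
- **(W2)** If $x$ is not a root, some step $x\to x'$, of level $u$ say, satisfies $\omega(x)=\omega(x')_{\ge u}u$.
- **(W3)** If $t$ is a letter of $\omega(x)$, some $z\in K_t^-(x)$ has a step of level $t$ and satisfies $\omega(z)=\omega(x)_{\ge t}$.

Indeed, every step of level $u$ satisfies $\omega(x)\le\omega(x')_{\ge u}u$, and so $\omega(x)_{>u}\le\omega(x')_{>u}$. The return path gives equality, which proves (W1). For (W2), take the first step of an optimal path. For (W3), stop an optimal path just before its first step of level $t$ and use (W1).

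**Lemma 8.** *There is a finite $F_2\subset\Lambda$ such that, for every $x$, all letters of $\omega(x)$ lie in $[x]+F_2-\langle\Delta_0\rangle$.*

*Proof.* By (D1), choose $\Delta_1\supset\Delta_0$ so that $\langle\Delta_1\rangle$ contains the positive elements of $\langle\Delta_0\rangle-Y-F_1$. We show, by downward induction on the letters $t$ of $\omega(x)$, that

$$t-b(K_t^-(x))\in F_1-\langle\Delta_1\rangle.\tag{7}$$

Follow an optimal path until just before its first step of level above $t$, or to its end if there is none. Call the state reached $z$. Then $z\in K_t(x)$. The clusters $K=K_t^-(x)$ and $K'=K_t^-(z)$ are distinct, since otherwise we could replace the initial segment and remove the letter $t$.

If $K$ does not contain $o(K_t(x))$, then (7) follows from Lemma 7(ii). Otherwise $K'$ does not contain it, so $t-b(K')\in F_1$. If $z$ is the end of the path, it is a root, so $b(K)=b(K')$ and (7) holds.

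In the remaining case the next larger letter is $t'=[z-y]$ for a complex $y$. The difference

$$t'-t=([z]-b(K'))-[y]-(t-b(K'))$$

is a positive element of $\langle\Delta_0\rangle-Y-F_1$, so it lies in $\langle\Delta_1\rangle$. Also $b(K)-b(K^-_{t'}(x))\in\langle\Delta_0\rangle$. Subtracting these two elements from (7) for $t'$ gives (7) for $t$.

By (W3) and Lemma 7(i), the element in (7) also lies in $\langle\Delta_0\rangle-Y$. By (D3) it lies in a fixed finite set $F_2$. Lemma 7(i) completes the proof. ∎

**Lemma 9.** *There is $k_0$ such that no letter occurs more than $k_0$ times in any $\omega(x)$.*

*Proof.* Suppose that the multiplicity of $t_n$ in $\omega(x_n)$ tends to infinity. We pass to subsequences freely. By (W3) we may assume that $t_n$ is the smallest letter, and that $t_n=[x_n-y]$ for a fixed complex $y$.

Let $t_n=t_n^0<t_n^1<\cdots$ be the distinct letters of $\omega(x_n)$, with multiplicities $k_n^0,k_n^1,\dots$. Make the offsets $t_n^1-t_n,\ t_n^2-t_n,\dots$ independent of $n$, one after another, for as long as possible. By Lemma 8 and (D2) this process stops. So there is $j\ge0$ such that the offsets up to $T_n:=t_n^j$ are constant, and one of the following holds.

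1. $T_n$ is the largest letter of $\omega(x_n)$ for every $n$.
2. $t_n^{j+1}-T_n$ eventually leaves every finite set.

Put $G_n=K_{T_n}(x_n)$, and call the clusters $K^-_{T_n}(z)\subset G_n$ its *children*. A child is *good* if the words of its states do not contain $T_n$. This is well defined by (W1). An optimal path from $x_n$, stopped before its first step above $T_n$ or at its end, finishes in a good child.

*Claim: for large $n$, a child $K$ is good exactly when $b(K)=b(G_n)$.*

In case 1, both conditions say that $K$ contains a root.

In case 2, let $K$ be good. On an optimal path from $o(K)$, the first step of level at least $T_n$ starts in $K$ and has level $t_n^{j+1}$. Hence

$$t_n^{j+1}-b(K)\in(\langle\Delta_0\rangle-Y)\cap(F_2-\langle\Delta_0\rangle),$$

which is a finite set. For large $n$ this forces $T_n-b(K)\notin F_1$, so $K$ contains $o(G_n)$ by Lemma 7(ii). Every other child $K'$ has $T_n-b(K')\in F_1$. It is therefore not good, and $b(K')\ne b(G_n)$. The claim follows.

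We may assume that $F^*=\{f\in F_1:f<T_n-b(G_n)\}$ does not depend on $n$. Call $z\in G_n$ *low* if $T_n-[z]>f$ for all $f\in F^*$. A good child $K$ contains the low state $o(K)$. Any other child $K$ has $T_n-b(K)\in F^*$, so it contains no low state.

By Dickson's lemma, choose $n<n'$ with $x_n\le x_{n'}$, with $k_n^i\le k_{n'}^i$ for $i\le j$, and with $k_n^0<k_{n'}^0$. Take the stopped optimal path from $x_n$ described above, and extend it by steps below $T_n$ to a low state. Its word has the letters $t_n^i$ with multiplicities $k_n^i$, for $i\le j$.

Translate this path by $x_{n'}-x_n$. Each $t_n^i$ becomes $t_{n'}^i$. The new path ends at a low state of $G_{n'}$, and hence in a good child. Continue from there by an optimal path.

The word of the combined path agrees with $\omega(x_{n'})$ above $T_{n'}$. Its other letters are the $t_{n'}^i$, with multiplicities $k_n^i$. It is strictly smaller than $\omega(x_{n'})$, a contradiction. ∎

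### 2.4 Proof of Proposition 6

By Lemma 8 and (D1) there is a finite $\Delta\supset\Delta_0$ of positive elements with the following property:

$$\text{if a step }x\to x'\text{ has level }u\text{, and }t<u\text{ is a letter of }\omega(x)\text{ or }\omega(x'),\text{ then }u-t\in\langle\Delta\rangle.\tag{8}$$

Let $Z_*$ consist of generators of the kernel of $[\,\cdot\,]$ and one preimage of each element of $\Delta$. Under our sign assumption, $p$, $q$ and $\lambda=p+q$ define homomorphisms $\Lambda\to\mathbb R$, and $p,q\ge\gamma$ on $\Delta$.

Below, $C$ depends only on the network and on $[\,\cdot\,]$. Since $\gamma\ge1$,

$$\sum_{a\in\langle\Delta\rangle\setminus\{0\}}e^{-p(a)}\le(1-e^{-\gamma})^{-|\Delta|}-1\le Ce^{-\gamma}.\tag{9}$$

Fix a class, and consider the nonempty prefixes $P$ of the words of its states. Let $\ell(P)$ be the last letter of $P$, and let $\hat q(P)$ be the maximum of $q$ over its letters. By (W3) and Lemma 8, all letters of $P$ lie in $\ell(P)+Y+F_2-\langle\Delta\rangle$. Hence

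$$q(\ell(P))\le\hat q(P)\le q(\ell(P))+C\|q\|.\tag{10}$$

Write $Q\rhd P$ if there is a step $x\to x'$, of level $u$, such that $P=\omega(x)$ and $Q$ is a prefix of $\omega(x')$ of the form $P_{\ge u}u^k$ with $k\ge1$. Then $Q>P$. Also $\hat q(Q)\ge\hat q(P)$ by (8).

**Chains are short.** There is an integer $L_0=L_0(\varrho)$ such that

$$P_0\rhd P_1\rhd\dots\rhd P_n\ \text{ and }\ \hat q(P_n)\ge\hat q(P_0)-\gamma\quad\Longrightarrow\quad n<L_0.\tag{11}$$

By (8) and induction, all letters of all the $P_i$ lie in $\ell(P_0)+Y+F_2-\langle\Delta\rangle$. By (10), $q(\ell(P_i))\ge q(\ell(P_0))-\gamma-C\|q\|$. So the representation of $\ell(P_i)$ uses at most $1+C\varrho$ summands from $\Delta$. The last letters therefore lie in a set $\Theta$ whose size is bounded in terms of $\varrho$.

Delete all letters outside $\Theta$. The resulting words still decrease strictly along the chain. By Lemma 9 there are at most $(k_0+1)^{|\Theta|}$ such words. This proves (11).

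**The function.** Let $\sigma=2s+\sigma_0$, where $\sigma_0$ is a constant fixed below. Put $L=(L_0+1)(2+\sigma_0)$, so that $\gamma\ge(L_0+1)\sigma$. Define

$$H(P)=\max\{\hat q(P_n)+n\sigma:\ P=P_0\rhd\dots\rhd P_n,\ n\ge0\}.$$

By (11), $\hat q$ drops by at least $\gamma$ in every $L_0$ links of a chain. Hence

$$\hat q(P)\le H(P)\le\hat q(P)+L_0\sigma,\qquad H(Q)\ge H(P)+\sigma\ \text{ if }Q\rhd P.\tag{12}$$

Set

$$W(x)=\sum_{Q\text{ a nonempty prefix of }\omega(x)}\exp\big(\lambda(\ell(Q))-H(Q)\big).$$

The term of $Q$ is at most $e^{p(\ell(Q))}$. So (a) follows from Lemmas 8 and 9 and (9).

Across a step of level $u$, the prefixes whose last letter exceeds $u$ cancel by (W1). The others contribute at most $Ce^{p(u)}$, by (8), (9) and Lemma 9. This is (b).

**Proof of (c).** Roots minimize $p$ on their class by Lemma 7(i), so $x$ is not a root. Put $P=\omega(x)$ and $I=e^{\lambda\cdot x-H(P)}$.

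Consider a step of level $u$, so that $e^{\lambda\cdot y}=e^{\lambda\cdot x-\lambda(u)}$. The positive terms of $e^{\lambda\cdot y}(W(x')-W(x))$ come from prefixes $Q$ of $\omega(x')$ that are not prefixes of $P$. They are of two kinds.

- If $\ell(Q)=u$, then $Q\rhd P$. By (12) the term is at most $e^{-\sigma}I$.
- If $\ell(Q)=t<u$, then $Q$ begins with $P_{>u}$. By (8),
$$\hat q(P)\le\max\{\hat q(Q),q(u)\}\le\hat q(Q)+q(u-t).$$
By (12) the term is at most $e^{L_0\sigma-p(u-t)}I$.

By (9) and Lemma 9, these terms add up to at most $Ce^{-\sigma}I$.

For the step in (W2), $P$ is not a prefix of $\omega(x')$, and it contributes $-I$. The sum in (c) is therefore at most

$$(Ce^{s-\sigma}-e^{-s})I\le-\tfrac12e^{-s}I,$$

once $\sigma_0$ is large. Finally $H(P)\le q\cdot x+C\|q\|+\gamma$, by Lemma 8 and (12). Since $1\le s\le\gamma$, this proves (c). ∎

## 3. A convex potential with aligned slopes

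**Proposition 10.** *Let $Z\subset\mathbb Z^d$ be finite and let $L:[1,\infty)\to[1,\infty)$ be any function. There is $\delta>0$ such that the following holds for every sufficiently large $S$.*

*There is a set of labels $\lambda\in\mathbb R^d$, at mutual distances $\|\lambda-\lambda'\|\ge\delta S$. Each label has a splitting $\lambda=p+q$, an intercept $h$ and a tolerance $s$. Say that $\lambda$ fits $c\in(0,\infty)^d$ if $\|\lambda-\log c\|\le s$. Then:*

*(i) $(p,q)$ is $(\gamma,\varrho)$-aligned on $Z$ for some $\varrho\ge1$ and some $\gamma\in[L(\varrho)s,S]$. Moreover $s\ge\delta S$ and $\|q\|\le S/\delta$.*

*(ii) $U(c)=\max_\lambda(p\cdot c-h)$ is locally a maximum of finitely many affine functions. If $\lambda$ does not fit $c$, then*

$$p\cdot c-h\le U(c)-\delta\,\|\lambda-\log c\|\min_ic_i .$$

*(iii) $U\ge0$. It vanishes when $\|\log c\|\le\delta S$ and is positive when $\|\log c\|>S$.*

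*Proof.* We construct the labels at scale 1 and then multiply by $S$.

**Step 1: critical values.** Enlarge $Z$ so that it is invariant under permutations of the coordinates and contains all $e_i$ and $e_i-e_j$. Working down from $k=d$, choose finite sets $\mathcal F_k$ of linear functions of $(\lambda_1,\dots,\lambda_{k-1})$ as follows. Call $\lambda_k-f(\lambda)$, with $f\in\mathcal F_k$, a *basic form of index $k$*. We require that each nonzero $\zeta\in Z$, and each nonzero difference of two members of one $\mathcal F_k$, be a multiple of a basic form. Let $\eta\in(0,1]$ be a lower bound for the absolute values of the multipliers.

The numbers $f(\lambda)$, $f\in\mathcal F_k$, are the *critical values* for $\lambda_k$. They include $0$ and, if $k\ge2$, also $\lambda_{k-1}$.

Let $\operatorname{gap}_k$ be the minimum of $1$ and the nonzero values $|\phi(\lambda)|$ of the basic forms of index at most $k$. Distinct critical values for $\lambda_k$ differ by at least $\eta\operatorname{gap}_{k-1}$.

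**Step 2: the splitting.** We define $q_k$ from $\lambda_1,\dots,\lambda_k$ so that every basic form $\phi$ of index at most $k$ satisfies

$$\phi(q)\text{ lies between }0\text{ and }\tfrac12\phi(\lambda),\qquad|\phi(q)|\ge(\eta/2)^k\operatorname{gap}_k\ \text{ if }\phi(\lambda)\ne0.\tag{13}$$

By (13) for $k-1$, the map $f(\lambda)\mapsto f(q)$ on critical values is well defined, increasing and $\frac12$-Lipschitz. Its distinct values differ by at least $\eta(\eta/2)^{k-1}\operatorname{gap}_{k-1}$.

Extend it to a continuous function $\chi$ on $\mathbb R$. Between consecutive critical values, give $\chi$ slope $\frac12$ on two end segments of equal length, and slope $0$ in between. Beyond each extreme critical value, give it slope $\frac12$ for length $1$ and slope $0$ afterwards.

Put $q_k=\chi(\lambda_k)$. The first part of (13) holds because $\chi$ is nondecreasing and $\frac12$-Lipschitz. The second holds because

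$$|q_k-f(q)|\ge\tfrac12\min\big\{|\lambda_k-f(\lambda)|,\ \eta(\eta/2)^{k-1}\operatorname{gap}_{k-1}\big\}.$$

By induction $\|q\|\le A$ for a constant $A\ge1$.

Put $p=\lambda-q$. With the earlier coordinates fixed, $p_k$ increases in $\lambda_k$ with slope between $\frac12$ and $1$. By (13), $p_i=p_j$ if $\lambda_i=\lambda_j$, and $p_i-p_j\ge\frac12(\lambda_i-\lambda_j)$ if $\lambda_i>\lambda_j$.

**Step 3: the labels.** Define

$$g_0=1,\qquad\gamma_n=\eta^{d+1}(\eta/2)^dg_n,\qquad g_{n+1}=\frac{\gamma_n}{10\,L(A/\gamma_n)},\qquad\varepsilon=g_{2^d}.$$

We choose $\lambda_1\ge\dots\ge\lambda_d$ in turn and keep a counter, starting from $n_0=0$. At stage $k$ let $r_k=g_{n_{k-1}+2^{d-k}}$. The allowed values of $\lambda_k$, called *tags*, are of two types.

- The critical values. For these, set $n_k=n_{k-1}$.
- The points of $\varepsilon\mathbb Z$ at distance at least $r_k$ from every critical value. For these *free* tags, set $n_k=n_{k-1}+2^{d-k}$.

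For $k\ge2$ we keep only the tags up to the *top tag* $\lambda_{k-1}$. The labels are all vectors obtained in this way, together with their permutations. The splitting is permuted with the label.

By induction, $\operatorname{gap}_k\ge\eta^kg_{n_k}$. Critical values at stage $k$ are therefore at least $10r_k$ apart. So two consecutive tags are either both free and $\varepsilon$ apart, or one is critical, one is free, and their distance lies in $[r_k,r_k+\varepsilon)$.

Between consecutive tags place a *separator* at distance $\varepsilon/2$ from a free one. Separators are at least $\varepsilon$ apart. Let $\theta_k^-$ and $\theta_k^+$ be the separators just below and above $\lambda_k$. A top tag has no $\theta_k^+$.

Let $n=n_d$. If $\lambda_k$ is critical, then $n<n_{k-1}+2^{d-k}$, so $r_k\le g_{n+1}$. This gives the first of the relations

$$|\theta_k^\pm-\lambda_k|\le2g_{n+1},\qquad\theta_1^-\ge\theta_2^-\ge\dots\ge\theta_d^-.\tag{14}$$

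For the second, note that $\theta_{k+1}^-\le\lambda_k-r_{k+1}+\varepsilon/2$. This is at most $\theta_k^-$, because $r_{k+1}\ge10\varepsilon$ always, and $r_{k+1}\ge10r_k$ when $\lambda_k$ is critical.

Give the label the parameters $\gamma=\gamma_n$, $\varrho=A/\gamma_n$ and $s=4g_{n+1}$. Alignment follows from (13). Distinct labels are at least $\varepsilon$ apart: this is clear for sorted labels, sorting does not increase distances, and unequal coordinates of one label differ by at least $\varepsilon$.

Now multiply $\lambda,p,q,\gamma,s$ and the separators by $S$. This gives (i).

**Step 4: the intercepts.** For a separator $\theta$ at stage $k$, let $w(\theta)\in[\varepsilon S/2,S]$ be the difference of $p_k$ between its two adjacent tags. Put

$$h=\sum_kh_k,\qquad h_k=\sum_{\theta\le\theta_k^-}w(\theta)e^\theta,$$

where the last sum runs over the separators at stage $k$. Permuted labels have the same intercept. For large $S$,

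$$e^{\lambda_k-S}\le h_k\le2Se^{\theta_k^-}.\tag{15}$$

So the *score* $p\cdot c-h$ tends to $-\infty$ as $\|\lambda\|\to\infty$, locally uniformly in $c\in(0,\infty)^d$. This is the first assertion of (ii).

**Step 5: improving a label.** We show that if $\lambda$ does not fit $c$, then some other label $\lambda'$ has a score larger by at least $\delta_1\|\lambda'-\lambda\|\min_ic_i$. Here $\delta_1>0$ does not depend on $S$. Index the coordinates so that $\lambda$ is nonincreasing, breaking ties by decreasing $c_i$.

*Case 1: $c_k>2c_i$ for some $i<k$.* Then $\lambda_i>\lambda_k$. Swapping these two coordinates gains

$$(p_i-p_k)(c_k-c_i)\ge\tfrac12(\lambda_i-\lambda_k)c_i .$$

In the remaining cases we assume $c_j\le2c_k$ whenever $j>k$.

*Case 2: $\log c_k>\theta_k^++\varepsilon S$ for some $k$.* Keep the earlier coordinates and raise $\lambda_k$ to the next tag. For $j>k$ in turn, take the smallest tag with $p_j'\ge p_j$. It exists because the top tag gives $p'_j=p'_{j-1}\ge p_j$. Then $0\le p_j'-p_j\le S$ for all $j$. The new lower separator at stage $k$ is $\theta_k^+$. By (14) and (15), the gain is at least

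$$\tfrac12\varepsilon Sc_k-2dSe^{\theta_k^+}\ge\tfrac14\varepsilon Sc_k .$$

*Case 3: $\log c_k<\theta_k^--\varepsilon S$ for some $k$.* Lower $\lambda_k$ to the previous tag. For $j>k$ in turn, take the largest tag with $p_j'\le p_j$. Then $p_j'\ge p_j-S$. This is clear unless the tag is the top one, and in that case $p'_j=p'_{j-1}\ge p_{j-1}-S\ge p_j-S$. The term $h_k$ decreases by $w(\theta_k^-)e^{\theta_k^-}$. By (14) and (15), the gain is at least

$$\tfrac12\varepsilon Se^{\theta_k^-}-2dSe^{\theta_k^--\varepsilon S}-2dSc_k\ge\tfrac14\varepsilon Sc_k .$$

In Cases 2 and 3 we have $\|\lambda'-\lambda\|\le(2A+1)S$, so the gain has the required size.

Suppose that none of the cases applies. By (14), $\log c_k\ge\lambda_k-3g_{n+1}S$ for every $k$, and $\log c_k\le\lambda_k+3g_{n+1}S$ for every non-top tag. If $\lambda_k$ is a top tag, take the first $i$ with $\lambda_i=\lambda_k$. It is not a top tag, and $\log c_k\le\log c_i+\log2$. Hence $\lambda$ fits $c$ when $S$ is large.

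**Step 6: conclusion.** Start from a label $\lambda$ that does not fit $c$ and improve it repeatedly. By Step 4 the process ends, at a fitting label $\lambda^*$. The total gain is at least $\delta_1\|\lambda^*-\lambda\|\min_i c_i$. Since

$$\|\lambda-\log c\|\le\|\lambda^*-\lambda\|+S\le(1+1/\varepsilon)\|\lambda^*-\lambda\|,$$

this proves (ii).

The vector $0$ is a label, with $p=0$. Subtract its intercept from all the intercepts, so that $U\ge0$. A nonzero label has $\|\lambda\|\ge10g_{n+1}S$, so it cannot fit $c$ when $\|\log c\|\le\varepsilon S$. The label $0$ does not fit $c$ when $\|\log c\|>S$. Now (iii) follows from (ii). ∎

## 4. Proof of Theorem 1

Take $Z,C_0,L$ from Proposition 6. Apply Proposition 10 to $Z$ and the function $(M+1)L$. We will choose $N$ first and $S$ afterwards.

Every maximizing label fits, which gives the gradient bound in (4). The statement about $\{U=0\}$ follows from Proposition 10(iii) for large $S$.

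For each label, let $W_\lambda$ be the function given by Proposition 6 with tolerance $(M+1)s$. Put $c=(x+N\mathbf 1)/V$ and

$$E_\lambda(x)=e^{V(p\cdot c-h)}=:\alpha_\lambda e^{p\cdot x},\qquad\mathcal W=\sum_\lambda\alpha_\lambda W_\lambda .$$

Then $E=\max_\lambda E_\lambda$. Write $D_\lambda=\|\lambda-\log c\|$. Since $V\min_ic_i\ge N$,

$$E_\lambda(x)\le e^{-\delta ND_\lambda}E(x)\qquad\text{if }\lambda\text{ does not fit }c.\tag{16}$$

At most $(2j+3)^d$ labels have $D_\lambda\le(j+1)\delta S$. Also $\|p\|\le\|\log c\|+D_\lambda+S/\delta$ and $\|\log c\|\le\log(N+V+|x|)$. If $\delta N>C_0$, Proposition 6(a) and (16) show that the sum converges and that $\mathcal W\le C(V+|x|)^CE$.

The rate (2) of a step equals $Va_rc^y$, where $\kappa_-(N+M)^{-M}\le a_r\le\kappa_+$. Hence there is a constant $C_1$, independent of $N$ and $S$, for which the following two estimates hold.

First, by Proposition 6(b), every label satisfies

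$$\mathcal L(\alpha_\lambda W_\lambda)(x)\le Ve^{C_1S+MD_\lambda}E_\lambda(x).\tag{17}$$

Second, let $S$ be large in terms of $N$. If $\lambda$ fits $c$, then $a_rc^y$ is within a factor $e^{(M+1)s}$ of $e^{\lambda\cdot y}$. If moreover $x$ does not minimize $p\cdot z$ on $\Gamma$, Proposition 6(c) gives

$$\mathcal L(\alpha_\lambda W_\lambda)(x)\le-Ve^{-C_1S}E_\lambda(x).\tag{18}$$

Labels that do not fit have $D_\lambda>\delta S$. By (16) and (17), their total contribution to $\mathcal L\mathcal W(x)$ is at most

$$Ve^{C_1S}E(x)\sum_{j\ge1}(2j+3)^de^{-(\delta N-M)j\delta S}\le\tfrac12Ve^{-C_1S}E(x).$$

The last inequality holds for all $S\ge1$ once $N$ is large. Fix such an $N$, and then fix $S$.

The number of fitting labels is bounded. Each of them either satisfies (18), or has $x$ as a minimizer of $p\cdot z$ on $\Gamma$. In the second case

$$E_\lambda(x)=\min_\Gamma E_\lambda\le\min_\Gamma E,$$

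so by (17) the label contributes at most $CV\min_\Gamma E$.

Now consider a maximizing label, which fits. If it satisfies (18), we obtain (5). Otherwise $E(x)=\min_\Gamma E$, and (5) holds with a larger constant.

It remains to prove the last assertions. Integrating the gradient bound in (4) gives

$$\Big|U(c)-\sum_ic_i\log c_i\Big|\le C(1+|c|),\tag{19}$$

so $E$ grows faster than exponentially. With $C$ as in (5), let

$$\mathcal D=\{x\in\Gamma:E(x)\le2C^2\min_\Gamma E\}.$$

This set is finite. Outside it, $-\mathcal L\mathcal W\ge VE/(2C)$. Since $\mathcal W\ge0$, the quantity $-\mathcal L\mathcal W$ is at most the total jump rate times $\mathcal W$. Therefore, for some constant $C'$,

$$\mathcal W(x)\ge\frac{E(x)}{C'(V+|x|)^{M}}\qquad(x\in\Gamma\setminus\mathcal D).\tag{20}$$

So $\mathcal W$ has finite sublevel sets on $\Gamma$, and $\mathcal L\mathcal W$ is bounded above. Optional stopping rules out explosion.

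In the Markov case, Foster's criterion [12] gives positive recurrence. Dynkin's formula gives

$$\frac1t\int_0^t\mathbb E_x[E(X_u)]\,du\le C^2\min_\Gamma E+\frac{C\,\mathcal W(x)}{Vt}.$$

Letting $t\to\infty$ and using Fatou's lemma proves (6). ∎

## 5. Consequences

From here on, $C$ may change from line to line.

### Proof of Theorem 2

Apply Theorem 1 with $\Omega=\{\mathbf 1\}$. By (19) and Stirling's formula, $|\log E(x)+\log\mu_V(x)|\le C(V+|x|)$. So (6) gives, for all $x,z\in\Gamma$,

$$\pi_{V,\Gamma}(x)\le e^{C(V+|x|+|z|)}\,\frac{\mu_V(x)}{\mu_V(z)}.$$

Let $n=4ed(V+|x|)$. Then

$$\mu_V\{|z|>n\}=\sum_{k>n}\frac{(dV)^k}{k!}\le2\Big(\frac{edV}{n}\Big)^n\le\Big(\frac V{V+|x|}\Big)^{|x|}\le\mu_V(x).$$

So the states with $|z|\le n$ carry at least half of $\mu_V(\Gamma)$. One of them has $\mu_V(z)\ge\mu_V(\Gamma)/(2(n+1)^d)$. Inserting this $z$ proves the theorem. ∎

### Proof of Theorem 3

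By (4), $E=1$ on $V\Omega$, so $\min_\Gamma E=1$. We may assume that $V$ is large, since bounded $V$ is covered by increasing $C$.

The function $U$ is convex and has a compact zero set. It is therefore bounded away from zero outside any neighbourhood of that set. So there are a compact $\Omega'\subset(0,\infty)^d$ and $\beta\in(0,\frac14]$ with

$$E(x)\ge e^{4\beta V}\qquad\text{whenever }x/V\notin\Omega'.$$

The stationary assertion now follows from (6).

By (19), $|x|\le C(V+\log E(x))$. Combine this with (5), (20) and the upper bound on $\mathcal W$. Outside $\mathcal D$ we obtain

$$\mathcal W\ge\frac{E^{1/2}}{CV^C},\qquad\text{and}\qquad\mathcal L\mathcal W\le-\frac{\mathcal W}{Cm^C}\ \text{ wherever }E\le e^m,\text{ for each }m\ge V.$$

Let $\tau$ be the hitting time of $\mathcal D$, and let $E^*=\sup_{t<\tau}E(X_t)$. Start from $z\notin\mathcal D$. The process $\mathcal W(X_t)$ is a supermartingale until $\tau$. The process $e^{t/(Cm^C)}\mathcal W(X_t)$ is a supermartingale until $\tau$, or until $E$ exceeds $e^m$ if that is earlier. Optional stopping gives, with a larger $C$,

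$$\mathbb P_z(E^*\ge e^m)\le CV^C\mathcal W(z)e^{-m/2}\qquad(m\ge0),\tag{21}$$

$$\mathbb P_z(\tau>Cm^C)\le CV^C\mathcal W(z)e^{-m/2}\qquad(m\ge V).\tag{22}$$

Since $\log\mathcal W(x)\le C(V+|x|)^2$, (22) gives $\mathbb P_x(\tau>C(V+|x|)^C)\le e^{-V}$. If $x\in V\Omega$, then $\tau=0$.

It remains to bound the probability that $\tau\le t$ and $X_t/V\notin\Omega'$. On this event, $t$ falls within an excursion from $\mathcal D$.

States of $\mathcal D$ have $|x|\le CV$, so excursions begin at rate at most $CV$. By (4), each begins at a state $z$ with $\mathcal W(z)\le CV^C$. The estimates (21) and (22) hold conditionally on the past at the start of each excursion. They give a deterministic bound $\psi(u)$ on the probability that an excursion lasts longer than $u$ and reaches $E\ge e^{4\beta V}$. We use (21) for $u\le CV^C$ and (22) for larger $u$. Summing over the starting time of the excursion gives

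$$\mathbb P_x(\tau\le t,\ X_t/V\notin\Omega')\le CV\int_0^\infty\psi(u)\,du\le CV^Ce^{-2\beta V}\le Ce^{-\beta V}.\qquad∎$$

### Proof of Theorem 5

The hyperplanes orthogonal to differences of complexes cut $\mathbb R^d$ into finitely many relatively open cones. Consider a cone on which some reaction has $p\cdot(y'-y)\ne0$. Among those reactions choose $y_*\to y_*'$ with $p\cdot y_*$ maximal. Endotacticity gives $p\cdot(y_*'-y_*)<0$ on the cone.

Let $y\to y'$ be a reaction with $p\cdot(y'-y)>0$ on the cone. On the closure of the cone, $p\cdot(y_*-y)\ge0$. By endotacticity this inequality is strict wherever $p\cdot(y'-y)>0$. The closure is finitely generated, so there is a constant $A_0$, common to all the cones, with

$$p\cdot(y'-y)\le A_0\;p\cdot(y_*-y).$$

Apply Proposition 10 with $Z$ the set of differences of complexes and $L\equiv2M$. Suppose that $\lambda$ fits $c$ and that $p$ is not orthogonal to $\mathcal S$. For a reaction as above, put $a=p\cdot(y_*-y)>0$. Alignment gives $q\cdot(y_*-y)\ge2Ms$, so $c^y\le e^{-a}c^{y_*}$. Since $ae^{-a}\le1$, we obtain for large $S$

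$$p\cdot\dot c\le c^{y_*}\big(-\kappa_-\gamma+|\mathcal R|\kappa_+A_0\big)\le-c^{y_*}.\tag{23}$$

For almost every $t$, the derivative of $U(c(t))$ equals $p\cdot\dot c$ for a maximizing label. Hence $U$ is nonincreasing along positive solutions.

Given a solution, first choose $S$ so large that $U(c(0))=0$. The solution stays in the compact set $\{U=0\}$. It is therefore global, bounded, and bounded away from the boundary.

Now fix one $S$ for which $U$ vanishes somewhere on the positive class $P$. Suppose $U(c)>0$ at a point $c\in P$. Then no maximizing slope is orthogonal to $\mathcal S$, since otherwise $c$ would minimize $U$ on $P$. By (23), $U$ decreases along each solution at a rate bounded away from zero until it reaches $0$. The required set is $P\cap\{U=0\}$. ∎

### Proof of Theorem 4

Let $\Omega$ be a compact neighbourhood of $c_0$ in $(0,\infty)^d$, and take $\Omega'$ from Theorem 3. Let $\varphi_t$ be the flow of (1), which is global by Theorem 5.

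We use Kurtz's law of large numbers in its exponential form [9]. For a compact $\Omega_1\subset(0,\infty)^d$ and $T,\epsilon>0$, there is $\beta>0$ such that

$$\sup_{z\in V\Omega_1}\mathbb P_z\Big(\sup_{t\le T}|X_t/V-\varphi_t(z/V)|>\epsilon\Big)\le Ce^{-\beta V}.\tag{24}$$

**(a)** The exponential moments are bounded by (6) and (19). Limit points are supported in $P\cap\Omega'$ by Theorem 3. They are invariant by (24) and stationarity.

**(b)** By weak reversibility, every vector of the lattice generated by the reaction vectors is a sum of reaction vectors. Let $\Omega_1\subset(0,\infty)^d$ be compact and convex, and let $V$ be large. Two states $z,z'\in V\Omega_1$ whose difference lies in the lattice are then joined by $O(|z-z'|)$ steps that stay within bounded distance of the segment $[z,z']$. In particular, $\Gamma_V/V$ becomes dense in $P$.

All rates along these paths are of order $V$. The balance equations then show that each step lowers $\log\pi_V$ by at most a constant. Applying this in both directions gives

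$$|\log\pi_V(z)-\log\pi_V(z')|\le C|z-z'|\qquad(z,z'\in\Gamma_V\cap V\Omega_1).$$

Some state of $V\Omega'$ has mass at least $V^{-d}/C$. The Arzelà–Ascoli argument now gives a subsequential limit $\Phi$ that is locally Lipschitz and has $\min\Phi=0$. By (6), $\Phi\ge U$.

Let $z_V/V\to c$. By (24) and stationarity, the states $z$ with $|z/V-\varphi_t(c)|\le\epsilon$ carry mass at least $\pi_V(z_V)/2$ for large $V$. There are $O(V^d)$ such states. Letting $V\to\infty$ and then $\epsilon\to0$ gives $\Phi(\varphi_t(c))\le\Phi(c)$.

**(c)** Global asymptotic stability is uniform on compact sets. Choose $T$ so that, for $t\ge T$, the flow $\varphi_t$ maps $(P\cap\Omega')\cup\{c_0\}$ into the ball of radius $\epsilon/4$ about $c_*$.

For $t\le T$, use (24). For $t>T$, Theorem 3 puts $X_{t-T}/V$ in $\Omega'$, except with probability $Ce^{-\beta V}$. This point lies in $x_V/V+\mathcal S$, and hence within $o(1)$ of $P\cap\Omega'$. Applying (24) on $[t-T,t]$ proves the uniform bound.

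Letting $t\to\infty$ gives $\pi_V(|X/V-c_*|>2\epsilon)\le e^{-\beta V}$. Together with (a) and (b), this gives the remaining assertions.

**(d)** Put $\xi=\sqrt V\,(X/V-c_*-x_V/V+c_0)\in\mathcal S$. Choose a positive definite quadratic form $B$ on $\mathcal S$ with $\nabla B(\xi)\cdot J\xi\le-2|\xi|^2$.

For small $\epsilon$, Taylor expansion gives $\mathcal LB(\xi)\le C-|\xi|^2$ wherever $|X/V-c_*|\le\epsilon$. Elsewhere, $|\mathcal LB|$ and $|\xi|^2$ are bounded by a polynomial in $V$ and $|X|$. By (a) and (c), that region contributes $o(1)$ to their stationary means. The stationary mean of $\mathcal LB$ is zero, so the stationary mean of $|\xi|^2$ is bounded. Hence the laws of $\xi$ are tight.

Kurtz's central limit theorem [10, Chapter 11] states that, on bounded time intervals and for convergent initial data, $\xi$ converges to the Ornstein–Uhlenbeck process with drift matrix $J$ and diffusion matrix $\sum_r\kappa_rc_*^y(y'-y)(y'-y)^{\mathsf T}$. So every limit point of the laws of $\xi$ is stationary for that process. Since $J$ is Hurwitz on $\mathcal S$, the stationary law is unique and Gaussian. ∎
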